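\documentclass[aps,prb,onecolumn,notitlepage,amsmath,amssymb]{revtex4-1}

\begin{document}

\title{Exact mobility edges in smooth quasiperiodic potentials in the continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Exact mobility edges of quasiperiodic systems are known for tight-binding chains and for arrays of delta functions. We obtain them for the Schr\"odinger equation on the line with a bounded, infinitely differentiable potential. We construct quasiperiodic potentials whose wave functions, sampled once per cell, obey a generalized Aubry-Andr\'e-Harper equation exactly and at all energies. The coupling and the relative phase of that equation depend on the energy. We determine all couplings that can occur: they are the cosine transforms of smooth functions supported in $[-1,1]$, in units of the cell length. Every Gevrey class of order above one can be reached, whereas no analytic potential admits a nontrivial reduction of this kind. The reduction gives the Lyapunov exponent and the mobility edges in closed form on the whole spectrum. In the cosine case it also gives the spectral type, for every irrational frequency and almost every phase. Any odd number of prescribed energies can be made the exact mobility edges, each lying in the spectrum. We also give a continuous solvable potential built from elementary functions.
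\end{abstract}
\maketitle

\section{Introduction}

A single-particle mobility edge (SPME) is an energy at which eigenstates change from localized \cite{Anderson} to extended. Quasiperiodic systems can have SPMEs in one dimension, and in special cases their positions are known exactly. The Aubry-Andr\'e-Harper (AAH) chain \cite{AAH} has none, because all its states localize at the same coupling. Exact SPMEs appear with exponentially decaying hopping \cite{BD}, with the rational potential of Ganeshan, Pixley and Das Sarma \cite{GPD}, and in mosaic lattices \cite{Mosaic}. Cai and Yu \cite{CaiYu} added a relative phase to the rational potential. With Avila's global theory \cite{Avila} they found the Lyapunov exponent (LE) on the spectrum and showed that the SPME lies on an ellipse. The spectral types of the models in Refs.~\cite{BD,GPD,Mosaic} were established in Ref.~\cite{WXYZZ}. More recent work covers modulated hopping, critical phases and Aharonov-Bohm chains \cite{Later}.

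All of these are lattice models. The SPME observed in shallow optical lattices \cite{Luschen} belongs to a Schr\"odinger equation in the continuum, where less is known. For smooth quasiperiodic potentials on the line there are proofs of localization at low energy and strong coupling \cite{FSW}, of extended states at high energy \cite{Eliasson}, and of their coexistence \cite{YZ14}. The edges have been located numerically \cite{Yao} or asymptotically in an adiabatic limit \cite{FK}. The closest exact result is that of Bellissard, Formoso, Lima and Testard \cite{BFLT}. They mapped a quasiperiodic comb of delta functions onto the AAH equation with a coupling proportional to $\sin\sqrt E/\sqrt E$. That map relies on the scatterers having zero range. To our knowledge, no bounded continuous quasiperiodic potential with a closed-form LE and exact SPMEs has been given.

Here we construct such potentials, as smooth as the reduction to a lattice equation allows. We use the sampling idea of Ref.~\cite{BFLT}, but replace the point scatterers by cells that all have the same Dirichlet spectrum. The deformation that produces such cells is classical \cite{GL,PT}, and isospectral cells have been used for other purposes in tight-binding chains \cite{Schmelcher}. The new steps are to choose the deformation so that a prescribed lattice equation results, to show that the cells then join smoothly, and to identify all couplings that can arise. The formulas of Ref.~\cite{CaiYu} then hold in the continuum, with the strength and the relative phase promoted from two numbers to an infinite-dimensional family of functions of the energy.

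Section II defines the models. Section III proves the reduction and derives the LE, the SPME and the spectral type. Section IV gives explicit examples and places the SPMEs at prescribed energies. Section V discusses the scope of the results.

\section{Model and Hamiltonian}

We study
\begin{equation}
H=-\frac{d^2}{dx^2}+U(x,\theta+\omega x),\qquad \omega=2\pi\beta,
\label{H}
\end{equation}
on $L^2(\mathbb R)$, with $\beta$ any irrational number. The real continuous function $U$ has period $1$ in its first argument and $2\pi$ in its second. The spectrum $\Sigma$ does not depend on $\theta$. We write $\theta_j=\theta+\omega j$ and $E=k^2$.

We say that $H$ \emph{reduces} to
\begin{equation}
\phi_{j+1}+\phi_{j-1}+W(E,\theta_j)\phi_j=\varepsilon(E)\phi_j,\qquad W(E,\theta)=\sum_a G_a(E)v_a(\theta),
\label{lat}
\end{equation}
if, for all real $E$ and $\theta$, the values $\phi_j=\psi(j)$ of every solution of $H\psi=E\psi$ obey Eq.~(\ref{lat}). The sum is finite. The $v_a$ are given real analytic $2\pi$-periodic functions, and $1,v_1,v_2,\dots$ are linearly independent. The main example is the potential of Ref.~\cite{CaiYu},
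\begin{equation}
W=2V\frac{\cos(\theta+\delta)}{1-b\cos\theta},\qquad Ve^{i\delta}=G(E)=G_1(E)+iG_2(E),\qquad 0\le b<1 .
\label{CY}
\end{equation}

We call a function of $E$ a \emph{form factor} if it equals
\begin{equation}
\int_{-1}^{1}\varphi(y)\cos ky\,dy
\label{ff}
\end{equation}
for a real even $\varphi\in C^\infty(\mathbb R)$ that vanishes outside $[-1,1]$. Integration by parts bounds it by $c_r(1+|k|)^{-r}e^{|\mathrm{Im}\,k|}$ for every $r$. A function is Gevrey of order $s$ if its derivatives of order $r$ are bounded by $B^{r+1}r!^s$ for some $B$. Order $s=1$ means analytic.

\medskip\noindent\textbf{Theorem 1.} \emph{(a) A $C^\infty$ function $U$ for which $H$ reduces to Eq.~(\ref{lat}), with some $\varepsilon(E)$, exists if and only if every $G_a$ is a form factor.
(b) If the corresponding $\varphi_a$ are Gevrey of order $s>1$, then $U$ can be chosen Gevrey of order $s$.
(c) If $U$ is analytic and $H$ reduces to Eq.~(\ref{lat}), then every $G_a$ vanishes.}
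\medskip

We define the potential in the rest of this section and prove the theorem in Sec.~III.

\subsection{Condition on the cells}

The potential in the cell $[j,j+1]$ is $q(x-j,\theta_j)$, where $q(x,\theta)=U(x,\theta+\omega x)$ for $0\le x\le1$. Let $y_1,y_2$ solve $-y''+qy=Ey$ with initial data $(1,0)$ and $(0,1)$ at $x=0$. Put $C=y_1(1)$, $S=y_2(1)$ and $D=y_2'(1)$. Then
\begin{equation}
\phi_{j+1}=C(\theta_j)\phi_j+S(\theta_j)\psi'(j),\qquad
\phi_{j-1}=D(\theta_{j-1})\phi_j-S(\theta_{j-1})\psi'(j).
\label{step}
\end{equation}
Add the two equations. Since $\phi_j$ and $\psi'(j)$ are arbitrary and $\beta$ is irrational, $H$ reduces to Eq.~(\ref{lat}) if and only if
\begin{equation}
S\ \text{does not depend on }\theta,\qquad C(E,\theta)+D(E,\theta-\omega)=\varepsilon(E)-W(E,\theta).
\label{cond}
\end{equation}

\subsection{The periodic background}

We use the Marchenko-Ostrovskii theorem \cite{MO,Marchenko} in the following form. Let $h_n>0$, $n\ge1$, decay faster than any power of $n$. Then there is a real $C^\infty$ potential $q_0$ of period $1$, with spectrum starting at $E=0$, that has two properties. The critical points of its discriminant $\Delta=C_0+D_0$ are its Dirichlet eigenvalues $\mu_n$, that is, the zeros of $S_0$. At these points
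\begin{equation}
C_0(\mu_n)=1/D_0(\mu_n)=(-1)^ne^{h_n}.
\label{MO}
\end{equation}
The function $d(k)=\Delta(k^2)$ is entire of exponential type $1$ and has only real zeros. It equals $2\cos\Theta(k)$, where the quasimomentum obeys $\mathrm{Im}\,\Theta\ge\mathrm{Im}\,k$ in the upper half plane.

Suppose that $2\cosh h_n\le M$ for all $n$. Then $|d|\le M$ on the real axis, and
\begin{equation}
|d'(k)|\le M,\qquad \sqrt{\mu_n}\ge\frac{4n}{M},\qquad -(\ln|d|)''(k)\ge\frac1{2\ln 2M}.
\label{bounds}
\end{equation}
The first bound is Bernstein's inequality. The second follows because $d(0)=2$ and $d$ changes by at least $4$ between consecutive extrema. For the third, the product of $d$ over its real zeros $k_l$ gives
\[
\ln\Big|\frac{d(k+iy)}{d(k)}\Big|=\frac12\sum_l\ln\Big(1+\frac{y^2}{(k-k_l)^2}\Big)\le-\frac{y^2}{2}(\ln|d|)''(k).
\]
At $y=2\ln2M$ the left side is at least $y/2$, since $|d(k+iy)|\ge2\sinh y\ge e^y/2$.

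Now let $W=\sum_aG_av_a$ with form factors $G_a$. The construction does not need linear independence, so a constant $v_a$ is allowed. Fix a closed strip around the real $\theta$ axis on which the $v_a$ are analytic. Choose a bounded function $w(E)$, decaying faster than any power, with $|W(E,\theta)|\le w(E)$ on this strip for $E\ge0$. Take $M\ge3+\sup w$ and define $h_n$ by
\begin{equation}
2\cosh h_n-2=2^{-n}+\sup\{w(E):E\ge(4n/M)^2\}.
\label{hn}
\end{equation}
These $h_n$ decay rapidly and $2\cosh h_n\le M$. By Eq.~(\ref{bounds}), the corresponding background satisfies
\begin{equation}
|W(\mu_n,\theta)|\le2\cosh h_n-2-2^{-n}.
\label{margin}
\end{equation}
Equations (\ref{MO}) and (\ref{margin}) remain true if a nonnegative constant is added to $q_0$.

\subsection{The quasiperiodic potential}

For each $n$ define the continued fraction $\rho_n$ by
\begin{equation}
\rho_n(\theta)=2\cosh h_n-(-1)^nW(\mu_n,\theta)-\frac1{\rho_n(\theta-\omega)}.
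\label{rho}
\end{equation}
To see that it exists, consider analytic periodic functions on the strip with $\sup|\rho-e^{h_n}|\le e^{h_n}-1$. They obey $|\rho|\ge1$ and $|e^{-h_n}-1/\rho|\le1-e^{-h_n}$. By Eq.~(\ref{margin}), the right side of Eq.~(\ref{rho}) maps this ball into the concentric ball of radius $e^{h_n}-1-2^{-n}$. There $|\rho|\ge1+2^{-n}$, so the map is a contraction. Its fixed point is real for real $\theta$. With $t_n=e^{-h_n}\rho_n$ we have
\begin{equation}
|t_n-1|\le h_n\ \text{ on the strip},\qquad t_n\ge e^{-h_n}\ \text{ for real }\theta .
\label{tn}
\end{equation}
Let $g_n$ be the real normalized Dirichlet eigenfunctions of $q_0$ on $[0,1]$. Our model is given by the Gelfand-Levitan formula \cite{GL,PT}
\begin{equation}
q(x,\theta)=q_0(x)-2\,\partial_x^2\ln\det\Big[\delta_{mn}+\big(t_m(\theta)-1\big)\int_0^xg_mg_n\,dx'\Big]_{m,n\ge1}.
\label{q}
\end{equation}

\section{Exact reduction, LE and SPME}

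\subsection{Reduction to the lattice equation}

We first check that Eq.~(\ref{q}) defines a smooth function on each closed cell. Truncate the matrix to finite size. Let $g$ be the column of the $g_n$, and put
\[
P=\int_0^xgg^T dx',\qquad X=\mathrm{diag}(t_n-1),\qquad \Omega=1+XP.
\]
We have $0\le P\le1$ and $P(1)=1$. If $Y\ge0$ is the negative part of $X$, then
\[
\det\Omega\ge\det(1-Y^{1/2}PY^{1/2})\ge\det(1-Y)\ge e^{-\sum_nh_n}.
\]
The matrix $XP$ is similar to $K_{mn}=(t_m-1)\sqrt{h_n/h_m}\,P_{mn}$. Each derivative of $g_n$ is bounded by a power of $n$. By Eq.~(\ref{tn}) and Cauchy's estimate in $\theta$, each derivative of $K_{mn}$ is therefore bounded by $\sqrt{h_mh_n}$ times a polynomial in $m$ and $n$. These bounds are summable. So $K$ is a smooth trace-class function, and the truncated potentials converge to $q$ uniformly with all derivatives.

We next compute $C$, $S$ and $D$ for a truncation. Put $u=\Omega^{-1}Xg$ and $\zeta=g^Tu=(\ln\det\Omega)'$, so that $q=q_0-2\zeta'$. With $\hat\mu=\mathrm{diag}(\mu_n)$, the Wronskian identity reads $\hat\mu P-P\hat\mu=gg'^T-g'g^T$. From $\Omega u=Xg$ we obtain
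\begin{align*}
\Omega u'&=X(g'-\zeta g),\\
\Omega u''&=X(g''-\zeta g'-\zeta'g-g\,g^Tu'),\\
\Omega\hat\mu u&=X(\hat\mu g-g\,g'^Tu+\zeta g').
\end{align*}
The sum of the last two lines gives $u''+\hat\mu u=qu$.

Let $y$ solve the background equation at an energy $E\ne\mu_n$, and put $J_n=(g_n'y-g_ny')/(E-\mu_n)$. Then $J'=gy$ and $u''^TJ=(q-E)u^TJ+u^Tg'y-\zeta y'$. It follows that $\psi=y-u^TJ$ obeys
\[
\psi'=y'-\zeta y-u'^TJ,\qquad \psi''=(q-E)\psi .
\]
At both ends of the cell $g=u=0$. There $\psi=y$ and $\psi'=y'-y\sum_nu_n'g_n'/(E-\mu_n)$, with
\[
u_n'(0)=(t_n-1)g_n'(0),\qquad u_n'(1)=(1-1/t_n)g_n'(1).
\]
Let a dot denote $\partial_E$. The standard identity $\int_0^1y_2^2\,dx=\dot S_0D_0$ at $E=\mu_n$ \cite{PT} gives $g_n'(0)^2=C_0/\dot S_0$ and $g_n'(1)^2=D_0/\dot S_0$. Using Eq.~(\ref{MO}), we find $S=S_0$ and
\begin{equation}
\frac{C-C_0}{S}=\sum_n\frac{(-1)^n(\rho_n-e^{h_n})}{\dot S(\mu_n)(E-\mu_n)},\qquad
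\frac{D-D_0}{S}=\sum_n\frac{(-1)^n(\rho_n^{-1}-e^{-h_n})}{\dot S(\mu_n)(E-\mu_n)}.
\label{CD}
\end{equation}
Since $1/\dot S(\mu_n)=O(n^2)$, these formulas survive the removal of the truncation.

Now insert Eq.~(\ref{rho}):
\begin{equation}
C(E,\theta)+D(E,\theta-\omega)=\Delta(E)-S(E)\sum_n\frac{W(\mu_n,\theta)}{\dot S(\mu_n)(E-\mu_n)}=\Delta(E)-W(E,\theta).
\label{red}
\end{equation}
The last step is the partial fraction expansion of $W/S$. It holds because $|S|\ge c\,e^{|\mathrm{Im}\,k|}/|k|$ on the large circles $|k|=\pi(n+\frac12)$ \cite{PT}, so that $W/S\to0$ on them. Hence Eq.~(\ref{cond}) holds with $\varepsilon=\Delta$.

\subsection{The cells join smoothly}

The derivatives of a potential at the ends of a cell can be read off at large negative energy $E=-\kappa^2$. The Riccati equation $\sigma'+\sigma^2=q+\kappa^2$ has the formal solution
\[
\sigma=\kappa+\sum_{r\ge1}a_r(x)\kappa^{-r},\qquad a_1=\frac q2,\qquad 2a_{r+1}=-a_r'-\sum_{i=1}^{r-1}a_ia_{r-i}.
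\]
Here $a_r$ is a nonzero multiple of $q^{(r-1)}$ plus a polynomial in lower derivatives. So the series at a point determines all derivatives of $q$ at that point. Let $\sigma_o$ and $\sigma_e$ be its odd and even parts in $\kappa$, which obey $\sigma_e=-\sigma_o'/2\sigma_o$. For $q\in C^\infty[0,1]$ and $\kappa\to+\infty$, the Liouville-Green expansion \cite{Olver} gives, to all orders,
\begin{equation}
\frac CS\sim\sigma_o(0)-\sigma_e(0),\qquad \frac DS\sim\sigma_o(1)+\sigma_e(1),\qquad
S\sim\frac{\exp\int_0^1\sigma_o\,dx}{2\sqrt{\sigma_o(0)\sigma_o(1)}} .
\label{WKB}
\end{equation}

Consider the junction between the cells with phases $\theta-\omega$ and $\theta$. Let $\sigma^-$ and $\sigma^+$ be the series on its left and right, and $\sigma^0$ the series of the background there. The sums in Eq.~(\ref{CD}) have rapidly decaying coefficients. They therefore have asymptotic expansions in powers of $1/E$, which are even in $\kappa$. This gives $\sigma_o^+=\sigma_o^-=\sigma_o^0$. Since $\Delta/S\sim2\sigma_o^0$, Eq.~(\ref{red}) then gives
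\[
\sigma_e^+-\sigma_e^-\sim W/S .
\]
The right side decays faster than any power of $\kappa$, because the $G_a$ are form factors. Hence $\sigma^+=\sigma^-$, and all $x$ derivatives match at the junction. This holds for every $\theta$, so the mixed derivatives match too, and $U\in C^\infty$. This proves the existence part of Theorem 1(a). The estimates for part (b) are in the Appendix.

\subsection{No other couplings occur}

Let $U$ be any $C^\infty$ function for which Eq.~(\ref{cond}) holds. Write $\sigma_o[\theta]$ for the odd series at $x=0$. By Eq.~(\ref{WKB}), the even part of the expansion of $\ln(2\kappa e^{-\kappa}S)$ is
\[
-\tfrac12\ln\big(\sigma_o[\theta]\,\sigma_o[\theta+\omega]/\kappa^2\big).
\]
It does not depend on $\theta$. So $\sigma_o[\theta+2\omega]=\sigma_o[\theta]$, and $\sigma_o$ is itself independent of $\theta$. Since $(\varepsilon-W)/S\sim2\sigma_o$, every difference $W(E,\theta)-W(E,\theta')$ is $O(e^\kappa\kappa^{-r})$ for all $r$.

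By the transformation operator representation \cite{Marchenko}, $C-\cos k$ and $D-\cos k$ have the form (\ref{ff}) with even kernels that are smooth on $[-1,1]$. The kernels are analytic on this closed interval when $q$ is analytic on $[0,1]$, since the successive approximations that define them then converge in a complex neighborhood. So the above difference is the transform of such a kernel $\varphi$. Integration by parts gives
\[
\int_{-1}^1\varphi(y)\cosh\kappa y\,dy\sim e^\kappa\sum_{r\ge0}(-1)^r\varphi^{(r)}(1)\kappa^{-r-1}.
\]
Therefore $\varphi$ and all its derivatives vanish at $\pm1$. The difference is a form factor, and it is zero when $U$ is analytic. By linear independence, each $G_a$ is a linear combination of such differences. This proves the rest of Theorem 1(a) and Theorem 1(c).

\subsection{LE, SPME and spectral type}

For the potential (\ref{CY}) define
\begin{equation}
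Z(E)=\frac b2\,\varepsilon(E)+G(E),\qquad
f(E)=\max_\pm\ln\left|\frac{Z\pm\sqrt{Z^2-b^2}}{1+\sqrt{1-b^2}}\right| .
\label{f}
\end{equation}
Let $\Lambda=\limsup_{n\to\infty}(-n^{-1}\ln\|n\beta\|)$, where $\|\cdot\|$ is the distance to $\mathbb Z$. It vanishes for almost every $\beta$, including the golden ratio.

\medskip\noindent\textbf{Theorem 2.} \emph{Let $U$ be continuous and let $H$ reduce to Eqs.~(\ref{lat}) and (\ref{CY}). For every $E\in\Sigma$ the LE of $H$ is
\begin{equation}
\gamma(E)=\max\{f(E),0\}.
\label{LE}
\end{equation}
The condition $f=0$ for an SPME reads
\begin{equation}
\Big(\frac b2\,\varepsilon(E)+G_1(E)\Big)^2+\frac{G_2(E)^2}{1-b^2}=1,
\label{ME}
\end{equation}
and has finitely many solutions above $\min\Sigma$. For almost every $\theta$, the spectrum is purely absolutely continuous where $f<0$ and purely singular where $f>0$.}

\emph{If $b=0$ and $G$ is real, then $f=\ln|G|$. For almost every $\theta$, the spectrum is then purely singular continuous where $0<f<\Lambda$, and pure point with exponentially decaying eigenfunctions where $f>\Lambda$. For $\Lambda=0$, the decay rate of $|\psi|+|\psi'|$ is exactly $\ln|G(E)|$.}
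\medskip

\emph{Transfer matrices.} Let $T(\theta)$ be the transfer matrix of Eq.~(\ref{lat}). If $S(E)\neq0$, Eq.~(\ref{step}) relates $(\phi_j,\phi_{j-1})$ to $(\psi(j),\psi'(j))$ by an invertible triangular matrix that is continuous in $\theta_j$. So $T$ is conjugate to the transfer matrix of one cell.

If $S(E)=0$, the cell matrix is triangular with diagonal $C,1/C$. The same is true of $T$ in a continuous frame whose first vector is $(1,1/C(\theta-\omega))$. Both then have LE $|\int\ln|C|\,d\theta/2\pi|$, and both are uniformly hyperbolic exactly when it is nonzero.

In both cases the two LEs agree. By Johnson's theorem \cite{Johnson}, $E\in\Sigma$ if and only if $T$ is not uniformly hyperbolic.

\emph{The LE.} We follow Refs.~\cite{Avila,WXYZZ,CaiYu}. Let $L(y)$ be the LE of the entire matrix function $2(1-b\cos\theta)T(\theta)/(1+\sqrt{1-b^2})$ on the line $\mathrm{Im}\,\theta=y$. It is even and convex in $y$. By Jensen's formula it equals the LE of $T$ for small $|y|$. The leading Fourier coefficient and continuity of the LE \cite{JMarx} give $L(y)-y\to f$ as $y\to\infty$. So the slope of $L$ is at most $1$, and $L(0)\ge f$.

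By Ref.~\cite{Avila}, the slope at $0^+$ is an integer. If it is $1$, then $L(0)=f$. If it is $0$ and $T$ is not uniformly hyperbolic, the same theory shows that $L$ vanishes near $y=0$, and $T$ is called subcritical. This proves Eq.~(\ref{LE}). It also shows that $T$ is subcritical when $E\in\Sigma$ and $f<0$.

The level set $f=0$ is the ellipse in the $Z$ plane with foci $\pm b$ and major semiaxis $1$, which is Eq.~(\ref{ME}). By Eq.~(\ref{cond}), its left side is entire in $E$. It is below $1$ for large $E$, because $C+D=2\cos k+O(1/k)$. So there are finitely many solutions above $\min\Sigma$.

\emph{Extended states.} Let $N(E)$ be the integrated density of states of $H$, which is continuous. A set of zero $dN$ measure carries no spectral weight for almost every $\theta$ \cite{PF}. In particular we may discard the zeros of $S$. The conjugacy above is homotopic to a constant. So the fibered rotation number $\varrho$ of $T$ obeys $2\varrho=\pm N$ modulo $1$ \cite{JMoser}.

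We use the following known result. Suppose $T$ is subcritical and $\|2\varrho-n\beta\|\ge c(1+|n|)^{-r}$ for some $c,r>0$ and all $n\in\mathbb Z$. Then $T$ is analytically conjugate to a family of rotations. This is Avila's almost reducibility theorem \cite{ARC} combined with the local theory of Ref.~\cite{Local}.

The arithmetic condition excludes a set of values of $N$ of zero Lebesgue measure, and hence a set of energies of zero $dN$ measure. At all other $E\in\Sigma$ with $f<0$, every solution of $H\psi=E\psi$ is bounded. The spectrum is purely absolutely continuous on such a set of energies \cite{Subord}. Where $f>0$, the Ishii-Pastur theorem \cite{PF} excludes absolutely continuous spectrum.

\emph{Localized states.} Let $b=0$ and let $G$ be real. Then Eq.~(\ref{lat}) is the AAH equation with potential $2\lambda\cos\theta_j$ and $\lambda=G(E)$. We use two results about that equation.

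(i) Let $|\lambda|>e^\Lambda$, and let $\|\theta/\pi+n\beta\|\ge c|n|^{-r}$ for some $c,r>0$ and all $n\neq0$. Then every nonzero solution with $\phi_j=O(1+|j|)$ decays exponentially. For $\Lambda=0$, the decay rate of $|\phi_j|+|\phi_{j-1}|$ is exactly $\ln|\lambda|$. This is Theorem 2.1 of Ref.~\cite{JL}.

(ii) For $1<|\lambda|<e^\Lambda$ there is no nonzero square-summable solution, at any phase or energy \cite{AYZ}.

The phases in (i) form a set of full measure that does not depend on $\lambda$. So (i) applies at all $E$ simultaneously. For spectrally almost every $E$, the equation $H\psi=E\psi$ has a nonzero solution that is $O(1+|x|)$ \cite{Simon82}. When $S(E)\ne0$, the quantities $|\psi|+|\psi'|$ on the $j$th cell, $\|\psi\|_{L^2(j,j+1)}$ and $|\phi_j|+|\phi_{j-1}|$ are comparable uniformly in $j$. Thus (i) gives pure point spectrum with the stated decay where $f>\Lambda$, and (ii) excludes eigenvalues where $0<f<\Lambda$. This completes the proof of Theorem 2.

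\section{Exact SPMEs in explicit and designed models}

\subsection{Two explicit potentials}

If continuity of $U$ is enough, we can take $q_0=0$ and deform only the lowest level. For any smooth periodic $t(\theta)>0$, Eq.~(\ref{q}) becomes
\begin{equation}
q(x,\theta)=-2\,\partial_x^2\ln\Big[1+\big(t(\theta)-1\big)\Big(x-\frac{\sin2\pi x}{2\pi}\Big)\Big].
\label{elem}
\end{equation}
This vanishes at $x=0$ and $x=1$, so $U$ is Lipschitz continuous. The derivation of Eq.~(\ref{CD}) applies with one term, $\mu_1=\pi^2$ and $h_1=0$. It gives Eq.~(\ref{cond}) with
\begin{equation}
\varepsilon-W=2\cos k-\Gamma(E)\Big[t(\theta)+\frac1{t(\theta-\omega)}-2\Big],\qquad
\Gamma(E)=\frac{2\pi^2\sin k}{k(\pi^2-k^2)} .
\end{equation}
Since $\Gamma=2\prod_{n\ge2}(1-E/n^2\pi^2)$, it decreases from $+\infty$ to $0$ on $E\le4\pi^2$, with $\Gamma(\pi^2)=1$. For $E>4\pi^2$ we have $|\Gamma|<1/3\pi$. Also $\min\Sigma\le\pi^2$, because $\pi^2$ is a Dirichlet eigenvalue of each cell.

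The first example is elementary. For real $p$ and $0<b<1$, take
\begin{equation}
t(\theta)=e^{p}\,\frac{1-b\cos(\theta+\omega)}{1-b\cos\theta}.
\end{equation}
Substitution gives Eq.~(\ref{CY}) with
\[
\varepsilon=2\cos k-2\Gamma(\cosh p-1),\qquad G=b\,\Gamma\,[\cosh p-\cosh(p+i\omega)].
\]
The relative phase of Ref.~\cite{CaiYu} thus appears whenever $p\ne0$. The exact SPME condition is
\begin{equation}
\big[\cos k+\Gamma(1-\cosh p\cos\omega)\big]^2+\frac{\Gamma^2\sinh^2p\,\sin^2\omega}{1-b^2}=\frac1{b^2}.
\end{equation}
If $b|\sinh p\sin\omega|>\sqrt{1-b^2}$, then $f>0$ for $E\le\pi^2$. Since $f<0$ at high energy, both sides of the ellipse then contain spectrum.

In the second example $t$ is the continued fraction $t(\theta)=a+2\lambda\cos\theta-1/t(\theta-\omega)$, with $\lambda>0$ and $a>2+2\lambda$. It converges by the argument of Sec.~II\,C. Now $b=0$ and $G=\lambda\Gamma$, so on the spectrum
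\begin{equation}
\gamma(E)=\max\Big\{0,\ \ln\Big|\frac{2\pi^2\lambda\sin k}{k(\pi^2-k^2)}\Big|\Big\}.
\end{equation}
For $1<\lambda\le3\pi$ there is exactly one SPME, with spectrum on both sides of it. For instance, let $\lambda=15\pi/16$ and let $\beta$ be the golden ratio. Then, for almost every $\theta$, the spectrum is pure point below $E=9\pi^2/4$ and purely absolutely continuous above it.

\subsection{Smooth potentials with prescribed SPMEs}

A solution of Eq.~(\ref{ME}) may fall in a spectral gap, as it may in lattice models. The freedom in Theorem 1 lets us choose the edges and also prevent this.

\medskip\noindent\textbf{Theorem 3.} \emph{Let $\beta$ be irrational, $s>1$, and $E_1<\dots<E_m$ with $m$ odd. There are a length $\ell$ and a Gevrey function $U$ of order $s$ such that the potential $U(x/\ell,\theta+\omega x/\ell)$, sampled at $x=j\ell$, reduces to the AAH equation with a coupling $G(E)\ge0$. The function $G-1$ vanishes exactly at the $E_i$ and changes sign at each. Every $E_i$ lies in the spectrum and is a limit of spectrum from both sides.}
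\medskip

By Theorem 2, the LE on the spectrum is $\ell^{-1}\max\{0,\ln G\}$. For $\Lambda=0$ and almost every $\theta$, the spectrum alternates between pure point and purely absolutely continuous at the $E_i$, starting with pure point below $E_1$.

\emph{The coupling.} Shift the energy so that $E_1>0$. Take a compactly supported even Gevrey function $\varphi\ge0$ of order $s$ with integral $1$, and put $\xi(E)=(\int\varphi\cos ky\,dy)^2$. Then $\xi$ decreases on $E\le0$, with $\xi(0)=1$ and $\xi'(0)<0$. For $E>0$ it lies in $[0,1)$, and it tends to zero at infinity. So for small $e_0>0$ we have $\xi'<0$ on $(-\infty,e_0]$ and $\xi<\xi(e_0)$ beyond $e_0$. By compressing $\varphi$ we make $e_0>E_m$. Each value $z_i=\xi(E_i)\in(0,1)$ is then taken only at $E_i$. Set
\[
G=R(\xi),\qquad R(z)=1+\big(1-z+z^2/2\big)^{\nu}\prod_{i=1}^m(z/z_i-1).
\]
We have $R(0)=0$ because $m$ is odd. For a large integer $\nu$ we have $R\ge0$ on $[0,\infty)$. The real zeros of $R-1$ are the $z_i$, and they are simple. So $G$ has the required sign pattern.

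\emph{Interpolating functions.} Let $L_i$ be a polynomial with $L_i(0)=0$ and $L_i(z_j)=\delta_{ij}$. Put
\[
\chi_i=R_i(\xi),\qquad R_i(z)=L_i(z)^2\,[1-L_i'(z_i)(z-z_i)]^2\,[1-(z-z_i)^2]^{\nu'} .
\]
For a large integer $\nu'$, the sum $\sum_iR_i$ has a strict local maximum, equal to $1$, at each $z_i$. On $[0,1]$ the sum is nonincreasing in $\nu'$, and it tends to zero uniformly away from the $z_i$. We can therefore fix $\nu'$ so that
\[
\chi_i(E_j)=\delta_{ij},\qquad \chi_i\ge0\ \text{ and }\ \sum_i\chi_i\le1\ \text{ for }E\ge0 .
\]
The functions $G$ and $\chi_i$ are polynomials in $\xi$ without constant term. They are thus cosine transforms of Gevrey functions supported in some interval $[-\ell,\ell]$. We take $\ell$ as the unit of length, which makes them form factors.

\emph{The background.} Put $A=3+4\sup_{E\ge0}G$. For $M>2A$, build $q_0$ as in Sec.~II\,B with
\[
w=(M-A)\sum_i\chi_i+4G\le M-3 .
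\]
Consider the real $k$ with $|d(k)|>M-A$. By the last bound in Eq.~(\ref{bounds}), between two consecutive zeros of $d$ they form at most one interval, of length at most
\[
4\sqrt{\ln(2M)\,\ln\frac{M}{M-A}} .
\]
By the first bound, distinct intervals are more than $1$ apart. Their total length in a fixed bounded set therefore tends to zero as $M\to\infty$. For large $M$ we can thus choose $\tau\in[0,E_1/2]$ such that no $\sqrt{E_i-\tau}$ lies in them. Replacing $q_0$ by $q_0+\tau$, we get $|\Delta(E_i)|\le M-A$ for all $i$.

\emph{The edges lie in the spectrum.} Take $W=\sum_i\Delta(E_i)\chi_i+2G\cos\theta$. It obeys $|W|\le w$ for $|\mathrm{Im}\,\theta|\le1$ and $E\ge0$. So Eq.~(\ref{q}) gives a Gevrey potential that reduces to the AAH equation with coupling $G$ and
\[
\varepsilon=\Delta-\sum_i\Delta(E_i)\chi_i,\qquad\text{so that }\ \varepsilon(E_i)=0 .
\]
The density of states of the AAH chain is symmetric about zero. Hence $2\varrho=1/2$ at $E_i$, and $N(E_i)\in\frac12+\mathbb Z$. On the closure of any gap, $N$ takes values in $\mathbb Z+\beta\mathbb Z$ \cite{JMoser}, which contains no point of $\frac12+\mathbb Z$. So $E_i$ is not in the closure of a gap. This proves Theorem 3.

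\section{Conclusion and discussion}

Exact SPMEs do not require a tight-binding approximation or point scatterers. The ellipse of Ref.~\cite{CaiYu} describes smooth quasiperiodic potentials on the line at all energies, once its parameters are replaced by the functions $\varepsilon(E)$ and $G(E)$. Theorem 1 identifies all possible $G$, and Theorem 3 uses this freedom to put the edges at chosen energies in the spectrum. At those edges the sampled wave function solves the critical AAH equation at zero energy. The localization length diverges there as $\ell/|G'(E_i)(E-E_i)|$.

The results have three limits. First, the potentials are designed, and we do not solve the bichromatic lattice. Theorem 1(c) shows that it has no nontrivial reduction of the form (\ref{lat}), but does not exclude other exact methods. Second, the statements on spectral type hold for almost every phase. Third, point spectrum is proved only for $b=0$ and real $G$. For general $b$ and $\delta$ we have shown that Eq.~(\ref{ME}) separates purely absolutely continuous spectrum from purely singular spectrum with positive LE.

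\appendix*
\section{Gevrey regularity}

Let the $\varphi_a$ be Gevrey of order $s>1$. Then $G_a(k^2)=O(e^{-c|k|^{1/s}})$ for real $k$. We choose $w$ with the same decay, as is also the case in Sec.~IV\,B. Equation (\ref{hn}) gives $h_n=O(e^{-c'n^{1/s}})$.

In the $n$th gap of $q_0$, $\ln|d|$ varies by $\ln\cosh h_n\le h_n^2/2$. By Eq.~(\ref{bounds}), the gap has length $O(h_n)$ in $k$, and so $O(nh_n)$ in $E$. A real periodic potential whose gap lengths are $O(e^{-cn^{1/s}})$ for some $c>0$ is Gevrey of order $s$ \cite{DM}. Hence $q_0$ is Gevrey of order $s$.

Differentiate $g_n''=(q_0-\mu_n)g_n$ repeatedly, and use $\mu_n=O(n^2)$ and $\binom ri\,i!^s\le r^{is}$. Induction on $r$ gives $|g_n^{(r)}|\le B^{r+1}(n+r^s)^r$, with $B$ independent of $n$ and $r$. Together with Eq.~(\ref{tn}) and Cauchy's estimate, this yields
\[
\sum_{m,n}|\partial_x^r\partial_\theta^lK_{mn}|\le B_1^{r+l+1}\,l!\sum_{m,n}\sqrt{h_mh_n}\,(m+n+r^s)^r\le B_2^{r+l+1}\,l!\,r!^s .
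\]
So $K$ is a Gevrey function with values in the trace class. The map $K\mapsto\ln\det(1+K)$ is analytic near its range, and therefore $q$ is Gevrey of order $s$ on the closed cell. All derivatives match at the junctions by Sec.~III\,B, so $U$ is Gevrey of order $s$ on the torus. This proves Theorem 1(b).

\end{document}
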